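# Normal integral bases in all dimensions, regular primes, and Vandiver's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Galois module structure of coherent cohomology for Galois covers of projective schemes over $\mathbb Z$. We prove Pappas's conjecture that an unramified cover of relative dimension $d$ has a normal integral basis when its degree is prime to an integer depending only on $d$. We also prove a localization theorem for tame covers. In the other direction, we construct unramified covers of odd degree with no normal integral basis. As a result, an odd prime $p$ satisfies Vandiver's conjecture if and only if all unramified $\mathbb Z/p$-covers have a normal integral basis, and it is regular if and only if all unramified $\mathbb Z/p^2$-covers have one.

## 1. Introduction

Let a finite group $G$ act tamely on a projective $\mathbb Z$-scheme $X$, and let $\mathcal F$ be an equivariant coherent sheaf. Then $R\Gamma(X,\mathcal F)$ is a perfect complex of $\mathbb ZG$-modules [Ch]. Write $\chi(X,\mathcal F)\in K_0(\mathbb ZG)$ for its class, and $\bar\chi(X,\mathcal F)$ for the image in the finite group
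$$\mathrm{Cl}(\mathbb ZG)=K_0(\mathbb ZG)/\langle[\mathbb ZG]\rangle .$$
This image vanishes exactly when $R\Gamma(X,\mathcal F)$ is represented by a bounded complex of finitely generated free modules. One then says that there is a *normal integral basis*.

Determining $\bar\chi$ is the main problem of geometric Galois module theory. The Riemann–Roch formulas of Burns–Chinburg [BC] and Köck [Kö] describe how power operations act on such classes for Dedekind schemes. Pappas [P2] extended these formulas to higher dimensions. The basic case is that of free actions, that is, of unramified covers $X\to X/G$.

Let $\mathcal R_d(G)\subset \mathrm{Cl}(\mathbb ZG)$ be the set of classes $\bar\chi(X,\mathcal F)$ with $G$ acting freely and $\dim X_{\mathbb Q}\le d$. It is a subgroup, by taking disjoint unions. Put $\mathcal R(G)=\bigcup_d\mathcal R_d(G)$.

Pappas made two conjectures [P1, Conjectures 1.8 and 1.7].

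- **(I)** For each $d$ there is an integer $Q(d)$ such that $\mathcal R_d(G)=0$ whenever $|G|$ is prime to $Q(d)$.
- **(II)** If Vandiver's conjecture fails for $p$, that is, if $p$ divides the class number of $\mathbb Q(\zeta_p)^+$, then $\bar\chi(X,\mathcal O_X)\neq0$ for some free action of $\mathbb Z/p$ on a flat $X$ of relative dimension less than $p-1$.

### Previous results

For $d=0$, (I) follows from Taylor's theorem [Ta]. Pappas proved it for groups with abelian Sylow subgroups [P1], and for $d=1$ with $Q(1)=6$ [P2]. He also showed that Vandiver's conjecture for $p$ implies $\mathcal R_d(\mathbb Z/p)=0$ for $d<p-1$ [P1].

For tame covers, Chinburg, Pappas and Taylor conjectured that a bounded multiple of $\bar\chi$ depends only on a formal neighbourhood of the ramification locus. They proved this for abelian $G$ under additional hypotheses [CPT]. For general $G$ and $d=1$, again under additional hypotheses, Pappas proved a variant which uses the whole ramified fibres [P2].

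To my knowledge, no group of odd order was known to have $\mathcal R(G)\ne0$.

### New results

Put
$$N(d)=2\prod_{i=1}^d |K_{2i}(\mathbb Z)|.$$
Every odd prime factor of $N(d)$ is irregular (see §4).

**Theorem 1.** *For every finite group $G$, each prime dividing $|\mathcal R_d(G)|$ divides both $|G|$ and $N(d)$. In particular, (I) is true.*

Hence $\gcd(N(d),|G|)^\delta$ kills $\mathcal R_d(G)$ for some $\delta$ depending only on $|G|$. This is the Localization Conjecture of [CPT] for free actions. Since $N(5)$ is a power of $2$ [We, VI.10], [DEKM], we get $\mathcal R_5(G)=0$ for every group of odd order.

**Theorem 2.** *Let $G$ act tamely on flat projective $\mathbb Z$-schemes $X,X'$ of relative dimension at most $d$, and freely outside a finite set $\Sigma$ of primes. Let $\mathcal F,\mathcal F'$ be equivariant vector bundles. Suppose that $(X,\mathcal F)$ and $(X',\mathcal F')$ are equivariantly isomorphic over $\mathbb Z_\ell$ for each $\ell\in\Sigma$. Then each prime dividing the order of $\bar\chi(X,\mathcal F)-\bar\chi(X',\mathcal F')$ divides both $|G|$ and $N(d)$.*

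**Theorem 3.** *An odd prime $p$ satisfies Vandiver's conjecture if and only if $\mathcal R(\mathbb Z/p)=0$. Moreover (II) is true, with $X/G$ integral.*

For cyclic $G$, let $D(\mathbb ZG)$ be the kernel of the map from $\mathrm{Cl}(\mathbb ZG)$ to the class group of the maximal order. A superscript $+$ denotes invariants under the involution $\iota:g\mapsto g^{-1}$.

**Theorem 4.** *Let $G$ be a cyclic $p$-group, with $p$ odd. Then $\mathcal R(G)\supset D(\mathbb ZG)^+$. Equality holds if $p$ satisfies Vandiver's conjecture.*

**Theorem 5.** *For an odd prime $p$, the following are equivalent:*

1. *$p$ is regular;*
2. *$\mathcal R(G)=0$ for every $p$-group $G$;*
3. *$\mathcal R(\mathbb Z/p^2)=0$.*

For example, some unramified cyclic cover of degree $37^2$ has no normal integral basis. There are infinitely many irregular primes, so $Q(d)$ cannot be chosen independently of $d$.

The vanishing results come from lifting $\chi$ through the assembly map of Selmer $K$-theory, whose source embeds in a Selmer group. The examples are given by explicit equations. We do not determine the $2$-part for groups of even order, and we do not prove the formal-neighbourhood version of Theorem 2.

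## 2. Reductions

These arguments follow ideas of Nakajima [Na] and Pappas [P2].

Let $H\subset G$ have index $n$. The element $e_H=[\mathbb Z[G/H]]-n$ acts by tensor product on $K_0(\mathbb ZG)$, on $\mathrm{Cl}(\mathbb ZG)$, and on the $K$-groups $G_i(G,X)$ of equivariant coherent sheaves. It commutes with $\chi$. If $G$ acts freely on a quasi-projective $X$, then $e_H$ acts through a rank zero element of $K_0(X/G)$, and hence nilpotently. Since $e_H+n=\mathrm{Ind}_H^G\mathrm{Res}^G_H$, we have
$$e_H^r x=0\quad\Longrightarrow\quad n^rx\in \mathbb Z[e_H]\cdot\mathrm{Ind}\,\mathrm{Res}\,x=\mathrm{Ind}\,\mathrm{Res}\,(\mathbb Z[e_H]x).\tag{2.1}$$

**Lemma 2.1.** *A power of $|G|$ kills $\mathcal R_d(G)$. This group is generated by the classes $\bar\chi(X,\mathcal O_X)$ with $X/G$ integral and flat of relative dimension at most $d$.*

*Proof.* The first claim is (2.1) with $H=1$.

The group $G_0(G,X)=G_0(X/G)$ is generated by structure sheaves of integral closed subschemes. So it remains to show that $\bar\chi=0$ when $X$ lies over $\mathbb F_\ell$. In that case $\chi$ lifts to $K_0(\mathbb F_\ell G)$, and the same argument shows that it is torsion modulo $[\mathbb F_\ell G]$. The quotient $K_0(\mathbb F_\ell G)/\langle[\mathbb F_\ell G]\rangle$ is torsion-free, because the projective cover of the trivial module occurs exactly once in $\mathbb F_\ell G$. So $\chi$ is a multiple of $[\mathbb F_\ell G]$, which is zero in $K_0(\mathbb ZG)$. ∎

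Put $\mathbb Z_\Sigma=\prod_{\ell\in\Sigma}\mathbb Z_\ell$ and $\mathbb Q_\Sigma=\prod_{\ell\in\Sigma}\mathbb Q_\ell$. In the setting of Theorem 2, put $\Delta=\chi(X,\mathcal F)-\chi(X',\mathcal F')$.

**Lemma 2.2.** *Let $p$ be any prime and $H$ a Sylow $p$-subgroup of $G$. If $\mathrm{Res}\,\Delta$ has trivial $p$-part in $\mathrm{Cl}(\mathbb ZH)$, then $\Delta$ has trivial $p$-part in $\mathrm{Cl}(\mathbb ZG)$.*

*Proof.* Let $Z$ be the union of the fibres over $\Sigma$, which is common to $X$ and $X'$. For large $r$, the classes $e_H^r[\mathcal F]$ and $e_H^r[\mathcal F']$ vanish away from $Z$. They therefore come from classes $w,w'\in G_0(G,Z)$.

These two classes have the same image in $G_0(G,X_{\mathbb Z_\Sigma})$. By the localization sequence, $w-w'$ comes from $G_1(G,X_{\mathbb Q_\Sigma})$, on which $e_H$ is nilpotent. So a power of $e_H$ kills $e_H^r\Delta=\chi(Z,w-w')$. Now apply (2.1). ∎

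## 3. Lifting the Euler characteristic

In §§3–4, $p$ is odd and $G$ is a $p$-group, unless stated otherwise. The symbol $\otimes$ also denotes the smash product of spectra.

### Selmer K-theory

We use the $p$-completion of Clausen's Selmer $K$-theory (see [CM]):
$$E=L_{K(1)}K\times_{L_{K(1)}\mathrm{TC}}\mathrm{TC}^\wedge_p .$$
It is a localizing invariant of small stable $\infty$-categories, with a natural map $K^\wedge_p\to E$. On $\mathbb Z[1/p]$-algebras it equals $L_{K(1)}K$. We need four known facts, in which $T$ denotes a finite $p$-power torsion spectrum.

**(K1)** The map $K(\mathbb Z_pG)^\wedge_p\to \mathrm{TC}(\mathbb Z_pG)^\wedge_p$ is bijective on $\pi_i$ for $i\geq0$ [HM]. In particular its target is $E(\mathbb Z_pG)$.

**(K2)** Let $A$ be $\mathbb Z[1/p,\zeta_{p^r}]$ or $\mathbb Q_p(\zeta_{p^r})$. Then $K(A)^\wedge_p\to E(A)$ is bijective on $\pi_i$ for $i\ge1$ and injective on $\pi_0$. This is the Quillen–Lichtenbaum theorem; see [Th] and [We, VI.7–8].

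**(K3)** The functor $E(-)\otimes T$ commutes with filtered colimits of commutative rings. It agrees with $K(-)\otimes T$ on strictly henselian local rings of residue characteristic $p$ [CMM].

**(K4)** On $\mathrm{Spec}\,\mathbb Z[1/p]$, the étale homotopy sheaves of $E\otimes T$ are locally constant with fibres $KU_*(T)$. The Galois group acts through $\Gamma=\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)=\mathbb Z_p^\times$, by Adams operations. This follows from Gabber–Suslin rigidity; see [Th], [CM].

The categories of $\Sigma$-torsion perfect complexes over $\mathbb ZG$ and over $\mathbb Z_\Sigma G$ agree. Hence every localizing invariant sends
$$\begin{matrix}\mathbb ZG&\to&\mathbb Z[1/\Sigma]G\\ \downarrow&&\downarrow\\ \mathbb Z_\Sigma G&\to&\mathbb Q_\Sigma G\end{matrix}\tag{3.1}$$
to a cartesian square.

**Lemma 3.1.** *The map $K_0(\mathbb ZG)\otimes\mathbb Z_p\to\pi_0E(\mathbb ZG)$ is injective.*

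*Proof.* Let $\Phi$ be the fibre of $K^\wedge_p\to E$. By Roquette's theorem, $\mathbb QG$ is a product of matrix algebras over fields $\mathbb Q(\zeta_{p^r})$. The order $\mathbb Z[1/p]G$ is maximal. So (K2) and Morita invariance give $\pi_i\Phi=0$ for $i\geq0$ on $\mathbb Z[1/p]G$ and on $\mathbb Q_pG$. The same holds on $\mathbb Z_pG$ by (K1).

The square (3.1) with $\Sigma=\{p\}$ now gives $\pi_0\Phi(\mathbb ZG)=0$. Finally, $K_0(\mathbb ZG)\otimes\mathbb Z_p$ injects into $\pi_0K(\mathbb ZG)^\wedge_p$, because $K_0(\mathbb ZG)$ is finitely generated. ∎

### The assembly map

For a $\mathbb Z$-linear category $\mathcal C$, put $\mathcal C[G]=\mathcal C\otimes_{\mathbb Z}\mathrm{Perf}(\mathbb ZG)$. The group $G$ acts on the functor $x\mapsto x\otimes\mathbb ZG$ by natural automorphisms. This gives the assembly map
$$\alpha:E(\mathcal C)\otimes BG_+\to E(\mathcal C[G]),$$
which is natural in $\mathcal C$ and in $G$. For a scheme $Y$ we write $E(Y[G])$ for $E(\mathrm{Perf}(Y)[G])$.

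We have $\Sigma^\infty BG_+=\mathbb S\oplus B$, where $B=\Sigma^\infty BG$. Choose a homology decomposition $B=\mathrm{colim}\,B_m$. Thus $B_0=0$, and $B_m/B_{m-1}$ is the Moore spectrum of $H_m(G,\mathbb Z)$ in degree $m$. Each $B_m$ is a finite $p$-power torsion spectrum.

Let $\mathcal V$ be the category of separated schemes of finite type over $\mathbb Z$, $\mathbb Q$ or $\mathbb Q_\Sigma$. On each of their small étale sites the $p$-cohomological dimension is bounded. For $Y$ over $\mathbb Q$, it is at most $2\dim Y+2$ [SGA4, X].

**Lemma 3.2.** *On $\mathcal V$, the presheaves $E(-[G])$, $E\otimes BG_+$ and $E\otimes (B/B_m)$ satisfy étale hyperdescent.*

*Proof.* Every $K(1)$-local localizing invariant satisfies étale hyperdescent on finite-dimensional schemes whose residue fields have bounded cohomological dimension [CM, Theorem 7.14]. This covers $L_{K(1)}K(-[G])$ and $L_{K(1)}\mathrm{TC}(-[G])$.

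For $\mathrm{TC}$ we use the usual argument on the affine étale site. We have $\mathrm{THH}(A[G])=\mathrm{THH}(A)\otimes (LBG)_+$, where $LBG$ is the free loop space. By étale base change, its homotopy groups form quasi-coherent sheaves. These satisfy hyperdescent on affines.

The functors $(-)^{hS^1}$ and $(-)^{tS^1}$ send an Eilenberg–Mac Lane spectrum to a product of shifts of itself, and they commute with Postnikov limits. So $\mathrm{TC}^-(-[G])$ and $\mathrm{TP}(-[G])$ satisfy hyperdescent. Hence so does $\mathrm{TC}(-[G])^\wedge_p$, which is the fibre of a map between their completions [NS].

This proves the claim for $E(-[G])$. Taking the group to be trivial proves it for $E$, and hence for $E\otimes T$ with $T$ finite. Filtered colimits of $p$-local hypersheaves are hypersheaves here. Indeed, the descent spectral sequences have boundedly many columns, and étale cohomology commutes with filtered colimits. The remaining claims follow. ∎

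**Proposition 3.3.** *Let $S$ be $\mathbb Z[1/\Sigma]$, $\mathbb Q$ or $\mathbb Q_\Sigma$. Let $X$ be a projective $S$-scheme with a free $G$-action, and let $\mathcal F$ be an equivariant vector bundle. There is a point*
$$y(X,\mathcal F)\in\Omega^\infty(E(S)\otimes BG_+)$$
*together with a path from $\alpha(y(X,\mathcal F))$ to the point of $\Omega^\infty E(SG)$ given by $R\Gamma(X,\mathcal F)$. These data are natural for isomorphisms and for base change.*

*If $S=\mathbb Q$ and $\dim X\le d$, then $y(X,\mathcal F)$ maps to zero in $\pi_0(E(\mathbb Q)\otimes B/B_{2d+2})$.*

*Proof.* The stack $\mathrm{Tors}_G$ of $G$-torsors on $\mathcal V$ is the étale sheafification of the constant presheaf $BG$. By Lemma 3.2, the map $BG\to\Omega^\infty(E\otimes BG_+)$ given by the unit extends uniquely to a map
$$\eta:\mathrm{Tors}_G\to\Omega^\infty(E\otimes BG_+).$$

There is also a map $\mathrm{Tors}_G\to\Omega^\infty E(-[G])$ which sends a torsor $\pi:X\to Y$ to the locally projective $\mathcal O_YG$-module $\pi_*\mathcal O_X$. On $BG$, both this map and $\alpha\eta$ classify the free module of rank one with its action of $G$ by automorphisms. The target is a sheaf, so the two maps are canonically homotopic.

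Put $Y=X/G$ and descend $\mathcal F$ to a vector bundle $\mathcal F_Y$ on $Y$. Since $S$ is regular, we have a functor
$$R\Gamma(Y,\mathcal F_Y\otimes-):\mathrm{Perf}(Y)\to\mathrm{Perf}(S).$$
It commutes with flat base change. Define $y(X,\mathcal F)$ to be the image of $\eta(X)$ under this functor. The induced functor on $\mathrm{Perf}(Y)[G]$ sends $\pi_*\mathcal O_X$ to $R\Gamma(X,\mathcal F)$. Naturality of $\alpha$ then gives the path.

For the last claim, note that on $Y_{\text{ét}}$ the map $\eta$ factors through the constant hypersheaf on $\Sigma^\infty BG_+$, by uniqueness. So the image of $\eta(X)$ in $\pi_0(E(Y)\otimes B/B_{2d+2})$ comes from a global section of the constant hypersheaf on $B/B_{2d+2}$. The homotopy sheaves of that hypersheaf are $p$-primary and vanish in degrees at most $2d+2$. Since $\mathrm{cd}_p\,Y\le 2d+2$, its global sections have $\pi_0=0$. ∎

**Corollary 3.4.** *In the setting of Theorem 2, let $r$ be the $\mathbb ZG$-rank of $\Delta$. There is a class $y\in\pi_0(E(\mathbb Z)\otimes B)$ which maps to zero in $\pi_0(E(\mathbb Q)\otimes B/B_{2d+2})$ and satisfies*
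$$\alpha(y)=\Delta-r[\mathbb ZG].$$

*Proof.* Consider the two pairs over $\mathbb Z[1/\Sigma]$, with the given isomorphism between them over $\mathbb Q_\Sigma$. By Proposition 3.3, their difference defines a point of the fibre of
$$E(\mathbb Z[1/\Sigma])\otimes BG_+\to E(\mathbb Q_\Sigma)\otimes BG_+ .$$
Under $\alpha$ it maps to the point defined by the two complexes $R\Gamma$ and their isomorphism over $\mathbb Q_\Sigma G$.

By (3.1), applied to the trivial group and to $G$, the source and target fibres are identified with the corresponding fibres for $\mathbb Z\to\mathbb Z_\Sigma$. The complexes are already defined over $\mathbb ZG$, and their isomorphism is already defined over $\mathbb Z_\Sigma G$. So we get a class $\tilde y\in\pi_0(E(\mathbb Z)\otimes BG_+)$ with $\alpha(\tilde y)=\Delta$. Over $\mathbb Q$ it restricts to $y(X_{\mathbb Q},\mathcal F)-y(X'_{\mathbb Q},\mathcal F')$.

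By naturality for $G\to1$, the component of $\tilde y$ in $\pi_0E(\mathbb Z)$ is $r$. Let $y$ be the other component. ∎

## 4. The source of the assembly map

### Selmer groups

Let $j:\mathrm{Spec}\,\mathbb Z[1/p]\to\mathrm{Spec}\,\mathbb Z$ be the inclusion. For a discrete $p$-primary $\Gamma$-module $A$, put
$$\mathrm{Sel}(A)=H^1(\mathrm{Spec}\,\mathbb Z,j_!A).$$
(For a related use of $j_!$ in $K$-theory, see [BM].)

The prime $p$ is totally ramified in $\mathbb Q(\mu_{p^\infty})$, so $H^0(\mathbb Z[1/p],A)=H^0(\mathbb Q_p,A)$. Therefore
$$\mathrm{Sel}(A)=\ker\big(H^1(\mathbb Z[1/p],A)\to H^1(\mathbb Q_p,A)\big)\subset H^1(\mathbb Q,A).$$
The functor $\mathrm{Sel}$ is left exact, since $H^0(j_!A)=0$. It also commutes with filtered colimits.

The simple modules are the $\mathbb Z/p(i)$. Restriction to $\mathbb Q(\zeta_p)$ and class field theory give
$$\mathrm{Sel}(\mathbb Z/p(i))\hookrightarrow\mathrm{Hom}_\Gamma\big(\mathrm{Cl}(\mathbb Z[\zeta_p]),\mathbb Z/p(i)\big).\tag{4.1}$$
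Artin–Verdier duality [Mi, II.3] and [We, VI.8.2] give
$$\mathrm{Sel}(\mathbb Z/p(-i))^\vee\cong H^2(\mathbb Z[1/p],\mathbb Z/p(i+1))\cong K_{2i}(\mathbb Z)/p\qquad(i\ge1).\tag{4.2}$$
Together these show that an odd regular prime never divides $N(d)$.

### The K-homology of B

Let $I$ be the augmentation ideal of the complex representation ring of $G$. By [At] and [AT], $KU^0(B)=I\otimes\mathbb Z_p$ and $KU^1(B)=0$. Dualizing, we get $KU_0(B)=0$ and an isomorphism of $\Gamma$-modules
$$M:=KU_1(B)\cong\mathrm{Hom}(I,\mu_{p^\infty}).\tag{4.3}$$
Here $\Gamma$ acts on $I$ by conjugating characters.

Let $M_i\subset M$ be the image of $KU_1(B_{2i})$. The group $KU_1(B_m/B_{m-1})$ is zero for even $m$. For $m=2i+1$ it is $H_{2i+1}(G)\otimes\pi_{-2i}KU$. Hence
$$M_{i+1}/M_i\ \text{ is a successive extension of copies of }\ \mathbb Z/p(-i).\tag{4.4}$$

The Hurewicz map $G^{\rm ab}=\pi_1B\to M$ has image $M_1$, and it is injective. To see the injectivity, we may assume by naturality that $G$ is cyclic. Then the homology of $B$ lies in odd degrees, and the Atiyah–Hirzebruch spectral sequence degenerates.

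**Proposition 4.1.** *There is an injection, natural in $G$,*
$$\pi_0(E(\mathbb Z)\otimes B)\hookrightarrow\mathrm{Sel}(M/M_1).$$
*If $y$ maps to zero in $\pi_0(E(\mathbb Q)\otimes B/B_{2d+2})$, then its image lies in $\mathrm{Sel}(M_{d+1}/M_1)$.*

*Proof.* Let $\mathcal H_t$ be the homotopy sheaves of $E\otimes B$ on $\mathrm{Spec}\,\mathbb Z$. By Lemma 3.2, the group $\pi_0(E(\mathbb Z)\otimes B)$ is filtered by subquotients of $H^t(\mathrm{Spec}\,\mathbb Z,\mathcal H_t)$ for $0\le t\le3$.

Away from $p$, the sheaves $\mathcal H_t$ are given by (K4). At $p$, (K3) shows that their stalks are $\pi_t(K(\mathbb Z_{(p)}^{sh})\otimes B)$. This group is $0$ for $t=0$ and $G^{\rm ab}$ for $t=1$. Three of the four terms now vanish.

- The sheaf $\mathcal H_0$ is zero.
- The sheaf $\mathcal H_2$ is torsion and supported at $p$, so $H^2(\mathcal H_2)=0$.
- The group $H^3(\mathcal H_3)$ is a quotient of $H^3(j_!M(1))$, which is dual to $\mathrm{Hom}_\Gamma(M,\mathbb Q_p/\mathbb Z_p)$. By (4.3), $M$ is divisible and an open subgroup of $\Gamma$ acts on it by the cyclotomic character. So this group is zero.

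The term $H^1(\mathcal H_1)$ receives no differentials. Thus $\pi_0(E(\mathbb Z)\otimes B)$ injects into it.

The Hurewicz map gives an exact sequence of sheaves
$$0\to G^{\rm ab}\to\mathcal H_1\to j_!(M/M_1)\to0 .$$
By Minkowski's theorem, $H^1(\mathrm{Spec}\,\mathbb Z,G^{\rm ab})=0$. This proves the first claim.

For the second claim, put $A=KU_1(B/B_{2d+2})$. This module contains $M/M_{d+1}$. In the descent spectral sequence for $E(\mathbb Q)\otimes B/B_{2d+2}$, the term $H^1(\mathbb Q,A)$ receives no differentials. So the class of $y$ in $H^1(\mathcal H_1)$ maps to zero in $H^1(\mathbb Q,A)$. The maps
$$\mathrm{Sel}(M/M_{d+1})\to\mathrm{Sel}(A)\to H^1(\mathbb Q,A)$$
are injective, and the claim follows. ∎

### Proof of Theorems 1 and 2

Let $G$ be any finite group, and let $p$ be a prime not dividing $\gcd(|G|,N(d))$. We must show that $\Delta$ has trivial $p$-part in $\mathrm{Cl}(\mathbb ZG)$. By Lemma 2.2, we may replace $G$ by a Sylow $p$-subgroup. If this is trivial there is nothing to prove. Otherwise $p\nmid N(d)$, and in particular $p$ is odd.

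By (4.2) and (4.4), $\mathrm{Sel}(M_{d+1}/M_1)=0$. So the class $y$ of Corollary 3.4 is zero, by Proposition 4.1. Lemma 3.1 gives $\Delta=r[\mathbb ZG]$ in $K_0(\mathbb ZG)\otimes\mathbb Z_p$. This proves Theorem 2.

Theorem 1 follows from Lemma 2.1 and the case $\Sigma=\emptyset$, $X'=\emptyset$. ∎

**Corollary 4.2.** *If $G$ is a cyclic $p$-group and $p$ satisfies Vandiver's conjecture, then $\mathcal R(G)\subset D(\mathbb ZG)^+$.*

*Proof.* By (4.3), complex conjugation acts on $M$ as $-\iota$. So the summand of $M/M_1$ on which $\iota=-1$ has composition factors $\mathbb Z/p(i)$ with $i$ even. Its Selmer group vanishes by (4.1). Hence $\iota$ acts trivially on $\pi_0(E(\mathbb Z)\otimes B)$.

By Lemmas 2.1 and 3.1 and Corollary 3.4, $\mathcal R(G)$ is then a $p$-group fixed by $\iota$. Vandiver's conjecture implies that $p$ does not divide the class number of any $\mathbb Q(\zeta_{p^r})^+$ [Wa, §10.1]. So $\mathcal R(G)$ maps to zero in the class group of the maximal order. ∎

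## 5. Proof of Theorem 3

Let $G=\mathbb Z/p$. We have $D(\mathbb ZG)=0$ by Rim's theorem, so Corollary 4.2 gives one direction.

Put $L=\mathbb Q(\zeta_p)$ and $L_p=\mathbb Q_p(\zeta_p)$. We recall the classical reflection argument [Wa, §10.2], whose relevance to this problem was found in [P1]. Suppose that complex conjugation has the eigenvalue $\epsilon=\pm1$ on $\mathrm{Cl}(L)/p$. Then there is an unramified extension $L(\beta^{1/p})/L$ of degree $p$ with
$$\bar\beta\equiv\beta^{-\epsilon}\bmod L^{\times p},\qquad(\beta)=\mathfrak a^p,\qquad\beta=v^p\ \text{ for some }v\in L_p^\times.\tag{5.1}$$
The last condition holds because the prime above $p$ is principal, and so splits in the extension.

Assume that Vandiver's conjecture fails for $p$, and take $\epsilon=1$. Then $\mathfrak a$ is not principal. Otherwise we could take $\beta$ to be a unit, hence a root of unity times a real unit. By (5.1) the real unit would be a $p$-th power, and the extension would be trivial or ramified.

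Let $V\subset\mathbb QG=\mathbb Q\times L$ be the invertible $\mathbb ZG$-lattice defined by
$$V[1/p]=\mathbb Z[1/p]\times\mathfrak a[1/p],\qquad V\otimes\mathbb Z_p=\mathbb Z_pG\cdot x,\quad x=(1,v).$$
Its class maps to $[\mathfrak a]\ne0$ in $\mathrm{Cl}(L)$. The product lattice $V^p$ is freely generated by $(1,\beta)$.

Multiplication gives a map $m:\mathrm{Sym}^p_{\mathbb Z}V\to V^p$. It satisfies $m(gf)=m(f)$, because $g^p=1$. We claim that
$$m(f)=(1,\beta)\quad\text{for some }f\in(\mathrm{Sym}^p_{\mathbb Z}V)^G .$$
This can be checked locally. Away from $p$, take any preimage and average it over $G$. At $p$, take $f=\prod_{g\in G}(gx)$. Its image is $x^p\prod_g g=(1,\beta)$, since $p$ is odd.

Let $X$ be the hypersurface $f=0$ in $\mathrm{Proj}\,\mathrm{Sym}_{\mathbb Z}V\cong\mathbb P^{p-1}_{\mathbb Z}$. A geometric fixed point of $G$ in this projective space is a nonzero form $\lambda:V\to k$ which is linear over some ring homomorphism $\mathbb ZG\to k$. Such a form induces a nonzero form $\lambda^{\otimes p}$ on $V^p$, and $f(\lambda)=\lambda^{\otimes p}(m(f))$. This value is nonzero, because $m(f)$ generates $V^p$.

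So $G$ acts freely on $X$. Every fibre of the projective space has a fixed point, so $f$ is nonzero on every fibre. Hence $X$ is flat of relative dimension $p-2$. The sheaf $\mathcal O(1-p)$ on $\mathbb P^{p-1}$ is acyclic, and therefore
$$R\Gamma(X,\mathcal O(1))\simeq V .$$
Thus $0\ne[V]\in\mathcal R_{p-2}(G)$. Lemma 2.1 now gives (II), with integral quotient. ∎

## 6. Proof of Theorem 4

By Corollary 4.2, it remains to realize $D(\mathbb ZG)^+$. Let $G$ be cyclic of order $q=p^s>1$, and let $C$ be its subgroup of order $p$.

### Generators of the kernel group

The maximal order is $\mathfrak M=\prod_{r=0}^s\mathbb Z[\zeta_{p^r}]$. Put $\mathfrak M_p=\mathfrak M\otimes\mathbb Z_p$. For $w\in\mathfrak M_p^\times$, let $\partial(w)$ be the class of the lattice which equals $\mathbb ZG$ away from $p$ and $w\mathbb Z_pG$ at $p$. The standard Mayer–Vietoris sequence gives
$$\partial:\mathfrak M_p^\times/\mathfrak M^\times(\mathbb Z_pG)^\times\xrightarrow{\ \sim\ }D(\mathbb ZG).\tag{6.1}$$
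Since $q\mathfrak M\subset\mathbb ZG$, the map $\partial$ kills $1+q\mathfrak M_p$. Write $\partial_r$ for its restriction to the factor $\mathbb Z_p[\zeta_{p^r}]^\times$.

**Lemma 6.1.** *Every element of $D(\mathbb ZG)^+$ is a sum of classes $\partial_r(v)$ such that, for some $N\geq1$, the power $v^{p^N}$ lies in the $p$-adic closure of $\mathbb Z[\zeta_{p^r}]^\times$. Moreover, $D(\mathbb ZG)$ is a $p$-group.*

*Proof.* Let $g$ generate $G$, and let $a$ be a positive integer prime to $p$. The unit $\sum_{0\le i<a}g^{ip^r}$ of $\mathbb Z_pG$ has component $a$ in the factors $0,\dots,r$. Its other components are cyclotomic units. By induction on $r$ and by continuity, each $\partial_r$ kills $\mathbb Z_p^\times$.

So $D(\mathbb ZG)$ is a quotient of the group of principal units, and is a $p$-group. Its plus part is generated by the images of the groups $U_r^+$ of principal units fixed by complex conjugation. The factor $r=0$ contributes nothing.

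For $r\geq1$, the norms to $\mathbb Q_p$ of principal units lie in $1+p^r\mathbb Z_p$. This group is already the norm of $1+p\mathbb Z_p$. So it suffices to use the elements of $U_r^+$ of norm one. These form a $\mathbb Z_p$-module of rank $[\mathbb Q(\zeta_{p^r})^+:\mathbb Q]-1$. By Brumer's theorem, which is Leopoldt's conjecture for abelian fields [Wa, §5.5], global units topologically generate a submodule of finite index. ∎

Fix such $r$, $v$ and $N$, and put $n=N+s$. We will show that $\partial_r(v)\in\mathcal R(G)$.

### An invariant polynomial

**Lemma 6.2.** *There are a homogeneous $G$-invariant polynomial $z\in\mathbb Z[t_\omega:\omega\in G/C]$ of degree $e>0$, and integers $b_0\ge0$ and $k\geq1$ with $k\equiv1\bmod p$, with the following property. In any field of characteristic different from $p$,*
$$t_\omega^{p^n}=c\ \text{ for all }\omega\quad\Longrightarrow\quad z(t)^{p^N}=p^{b_0}c^k .$$

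*Proof.* Consider the graded ring
$$\Theta=\mathbb Z[1/p][c^{\pm1}][t_\omega]/(t_\omega^{p^n}-c),\qquad\deg t_\omega=1 .$$
It is finite étale over $\mathbb Z[1/p][c^{\pm1}]$. It is therefore a product of graded domains, which are permuted by $G$.

Let $\Theta_0$ be one factor, and let $t\in\Theta_0$ be the image of some $t_\omega$. Suppose that $h\in G$ stabilizes $\Theta_0$. Then $h(t)=\zeta t$ with $\zeta^{p^n}=1$. Since $h$ has $p$-power order, $h(\zeta)=\zeta^\delta$ with $\delta\equiv1\bmod p$. From $h^q=1$ we get
$$\zeta^{1+\delta+\dots+\delta^{q-1}}=1 .$$
As $p$ is odd, the exponent has $p$-adic valuation $s$. Hence $\zeta^q=1$, and $h$ fixes $t^q$.

Choose one factor in each $G$-orbit, and transport $t^q$ along the orbit. This gives a homogeneous element $\tau\in\Theta^G$ with $\tau^{p^N}=c$. For large $m$, the element $c^m\tau$ lifts to a homogeneous polynomial in the $t_\omega$ over $\mathbb Z[1/p]$. Average this lift over $G$, and multiply it by a power of $p$, to obtain $z$.

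The identity holds for $c\neq0$, with $k=1+mp^N$. For $c=0$ both sides vanish. ∎

### The cover

Put $R=\mathbb Z[\zeta_{p^r}]$ and
$$b=sp^N+b_0+k(p+p^2+\dots+p^n).$$
Choose $a\in R$ with $a\equiv v\bmod p^b$. Choose $u\in R^\times$ with $u\equiv v^{p^N}\bmod p^b$. The ring
$$R'=R[\gamma]\big/\big(\gamma^k-p^{-b}(u-a^{p^N})\big)$$
is free of rank $k$ over $R$. In it we have
$$a^{p^N}+p^b\gamma^k=u.\tag{6.2}$$

Take variables $x_0$ and $x_{i,g}$ of degree one, for $1\le i\le n$ and $g\in G$. Let $G$ fix $x_0$ and $R'$, and translate the index $g$. For a coset $\omega\in G/C$, put
$$P_{i,\omega}=\prod_{g\in\omega}x_{i,g},\qquad T_{i,\omega}=\sum_{g\in\omega}x_{i,g}.$$
Let $\mathcal A$ be the quotient of $R'[x_0,x_{i,g}]$ by the relations
$$P_{i,\omega}=x_0^{p-1}T_{i+1,\omega}\quad(1\le i<n),\qquad P_{n,\omega}=\gamma x_0^p.\tag{6.3}$$
Finally, put
$$\varphi=ax_0^e+q\,z\big((T_{1,\omega})_\omega\big)\in\mathcal A_e^G,\qquad X=\mathrm{Proj}(\mathcal A/\varphi\mathcal A).$$

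**Lemma 6.3.** *The group $G$ acts freely on $X$.*

*Proof.* Otherwise some geometric point is fixed by $C$.

Suppose that $x_0=0$ at this point. The coordinate vector is an eigenvector of $C$. So, for each $i$ and $\omega$, the coordinates $x_{i,g}$ with $g\in\omega$ are either all zero or all nonzero. By (6.3) their product is zero. Hence all coordinates vanish, which is impossible.

We may therefore take $x_0=1$. Then $x_{i,g}$ depends only on $i$ and the coset $gC$. In characteristic $p$ we have $\varphi=a\neq0$, which is a contradiction.

In any other characteristic, (6.3) reads $x_{i,g}^p=p\,x_{i+1,g}$ and $x_{n,g}^p=\gamma$. It follows that
$$T_{1,\omega}^{p^n}=p^{p+\dots+p^n}\gamma\quad\text{for all }\omega .$$
Lemma 6.2 gives $(qz)^{p^N}=p^b\gamma^k$. The equation $\varphi=0$ gives $a=-qz$. Then (6.2) gives $u=0$, although $u$ is a unit. ∎

### Its Euler characteristic

Let $\rho:G\to R^\times$ be the character which identifies the $r$-th factor of $\mathfrak M$ with $R$. We write $(\rho)$ for twisting a $G$-action by $\rho$.

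**Lemma 6.4.** *For $m\gg0$, we have $\bar\chi(X,\mathcal O(m)(\rho))=k\,\partial_r(v)$.*

*Proof.* Use the degree reverse lexicographic order, with $x_0$ last. The relations (6.3) are monic, with pairwise coprime leading monomials $P_{i,\omega}$. So they form a Gröbner basis. The monomials divisible by no $P_{i,\omega}$ therefore form an $R'$-basis of $\mathcal A$.

The group $G$ permutes this basis. A monomial fixed by $C$ is a product of powers of $x_0$ and of the $P_{i,\omega}$. So the only basis elements with nontrivial stabilizer are the powers of $x_0$.

Put $W=\mathcal A_{m-e}(\rho)$. It follows that
$$W\cong R'(\rho)\oplus F_1,\qquad\mathcal A_m(\rho)=x_0^eW\oplus F_2,$$
where $F_1$ and $F_2$ are free $R'G$-modules, and $x_0^eW\cong W$.

The first component of $\varphi:W\to x_0^eW\oplus F_2$ is an endomorphism $\psi=a+q\theta$ of $W$, with $\theta\in\mathrm{End}_{\mathbb ZG}(W)$. It is invertible at $p$. So it is injective, and its cokernel is finite of order prime to $p$.

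For $m\gg0$, the complex $R\Gamma(X,\mathcal O(m)(\rho))$ is the module $\mathrm{coker}\,\varphi$. There is an exact sequence
$$0\to F_2\to\mathrm{coker}\,\varphi\to W/\psi W\to0 .$$
Thus $\bar\chi=[W/\psi W]$.

Let $w$ be the determinant of $\psi$ on $W\otimes\mathbb Q$, taken over each field factor of $\mathbb QG$. It lies in $\mathfrak M\cap\mathfrak M_p^\times$. Let $J\subset\mathbb ZG$ be the ideal which is generated by $w$ away from $p$, and is the unit ideal at $p$.

For $\ell\ne p$, the ring $\mathbb Z_\ell G$ is a product of discrete valuation rings. So $W/\psi W$ and $\mathbb ZG/J$ have the same composition factors, and all these factors have finite projective dimension over $\mathbb ZG$. The lattice $w^{-1}J$ represents $\partial(w^{-1})$. Hence
$$\bar\chi=-[J]=\partial(w).$$

Over $\mathbb Z_p$ we have $\psi=a(1+qa^{-1}\theta)$. The endomorphism $a^{-1}\theta$ preserves the lattice $\mathfrak M_pW$. So the second factor has determinant in $1+q\mathfrak M_p$, which $\partial$ kills.

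The determinant of $a$ on $F_1$ lies in $\mathbb Z_p^\times\subset(\mathbb Z_pG)^\times$. Its determinant on $R'(\rho)\cong R(\rho)^k$ is $a^k$ in the $r$-th factor and $1$ in the others. Since $a\equiv v\bmod q$, we conclude that $\partial(w)=k\,\partial_r(a)=k\,\partial_r(v)$. ∎

The integer $k$ is prime to $p$, and $D(\mathbb ZG)$ is a $p$-group. So $\partial_r(v)\in\mathcal R(G)$. By Lemma 6.1, this proves Theorem 4. ∎

## 7. Proof of Theorem 5

Theorem 1 gives (1)⇒(2), and (2)⇒(3) is clear. Let $p$ be irregular and $G=\mathbb Z/p^2$. We show that $\mathcal R(G)\ne0$.

**Case 1: Vandiver's conjecture fails for $p$.** Induce the cover of §5, with its sheaf, from $\mathbb Z/p$ to $G$. The class of the induced cover maps to $[\mathfrak a\,\mathbb Z[\zeta_{p^2}]]$ in the class group of $\mathbb Q(\zeta_{p^2})$. By (5.1), $[\mathfrak a]$ is a nonzero element of the minus part of the $p$-class group. Minus parts inject in the cyclotomic tower [Wa, Proposition 13.26], so the class is nonzero.

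**Case 2: Vandiver's conjecture holds for $p$.** By Theorem 4, it suffices to show that $D(\mathbb ZG)^+\ne0$. This is known [KM], and we include a proof.

Let $\mathrm{Nm}$ be the norm from $\mathbb Q_p(\zeta_{p^2})$ to $\mathbb Q_p(\zeta_p)$. For $h\in\mathbb Z_p[T]$, we have $\mathrm{Nm}\,h(\zeta_{p^2})\equiv h(\zeta_p)\bmod p$. So by (6.1), the map $(w_0,w_1,w_2)\mapsto w_1/\mathrm{Nm}(w_2)$ induces a surjection, compatible with the involutions,
$$D(\mathbb ZG)\to\mathrm{coker}\big(\mathbb Z[\zeta_p]^\times\to(\mathbb Z[\zeta_p]/p)^\times\big).$$

The plus part of the $p$-primary part of $(\mathbb Z[\zeta_p]/p)^\times$ is an $\mathbb F_p$-vector space of dimension $(p-3)/2$. The group of real units modulo $p$-th powers has the same dimension. So it suffices to show that the map from the second space to the first has a kernel.

Take $\epsilon=-1$ in (5.1). Then $[\mathfrak a]$ is $p$-torsion and fixed by conjugation, so it is trivial. We may therefore take $\beta$ to be a unit. The real unit $\beta\bar\beta$ is congruent to $\beta^2$ modulo $p$-th powers. It is thus a $p$-th power at $p$ but not globally, and it gives a nonzero element of the kernel. ∎
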